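\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\id}{Id}

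\begin{document}

\title[Twists along isotropic spheres]{Twists along isotropic spheres and infinitely generated symplectic mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct symplectomorphisms of $V\times S^2$ and $V\times\C$ that are supported near isotropic two-spheres. They are smoothly, and even formally, isotopic to the identity, yet spheres in different homology classes give independent mapping classes of infinite order. It follows that in every even dimension at least six there are toric manifolds and subcritical Stein manifolds whose symplectic mapping class group is not finitely generated, and whose symplectomorphism group has homotopy groups of infinite rank in every even degree.
\end{abstract}

\maketitle

\section{Introduction}

The standard sources of non-trivial symplectic mapping classes are Dehn twists along Lagrangian spheres and their fibered relatives. In dimension four the square of a Dehn twist is smoothly trivial, and Seidel showed that it is often symplectically non-trivial \cite{Seidel:lectures}. For fibered Dehn twists along a Boothby--Wang boundary, criteria for non-triviality were found by Biran and Giroux \cite{BG}, by Chiang, Ding and van Koert \cite{CDvK} and by Uljarevi\'c \cite{Uljarevic}. Two difficulties are singled out in \cite{CDvK}. One is the lack of a general construction in manifolds without Lagrangian spheres. The other is to find symplectically non-trivial maps that are smoothly trivial, a property that fibered twists often lack. We address both, in all dimensions from six on.

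Symplectic mapping class groups can be large. Infinitely generated groups of homologically or smoothly trivial classes were found for K3 surfaces by Sheridan and Smith \cite{SheridanSmith} and for blow-ups of tori by Smirnov \cite{Smirnov}. Keating and Smith \cite{KeatingSmith} gave a Stein manifold of finite type whose compactly supported symplectic mapping class group is infinitely generated, using Dehn twists along Lagrangian $3$-spheres.

There are two classes of manifolds for which one might expect small groups. The first consists of subcritical Stein manifolds. They contain no Lagrangian spheres, their symplectic homology vanishes, and they are classified by an $h$-principle \cite{CE}. The second consists of toric manifolds. Pinsonnault \cite{Pinsonnault} raised the problem of whether a toric four-manifold can have infinite symplectic mapping class group, and this has the following answer \cite{LLW}.

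\begin{theorem*}[Li, Li and Wu]
A symplectomorphism of a closed toric four-manifold that acts trivially on homology is symplectically isotopic to the identity. The symplectic mapping class group of such a manifold is finite.
\end{theorem*}

We shall see that both expectations fail from dimension six on. Let $n\geq 3$, and let $(V,\omega)$ be a connected symplectic manifold of dimension $2n-2$. We consider two cases.
\begin{itemize}
\item[(C)] $V$ is closed, $\omega(\pi_2(V))\subset\Z$, and $M=V\times S^2$, where $S^2$ has area $1$.
\item[(L)] $V$ is a Liouville manifold of finite type, and $M=V\times\C$.
\end{itemize}
For $k\geq 0$, let $\cA_k$ be the set of spherical classes $A\in H_2(V;\Z)$ such that
$$
\omega(A)=0,\qquad c_1(A)=2-n-k,\qquad x(A)\neq0\ \text{ for some } x\in H^2(V;\C) \text{ with } x^2=0 .
$$
The last condition follows from the first two if $n=3$ or if $H^4(V;\Q)=0$. Our main result is the following (Theorem~\ref{thm:main}).

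\begin{theorem*}
In both cases, and for every $k\geq0$, there is an injective homomorphism
$$
\bigoplus_{A\in\cA_k}\Z\longrightarrow\pi_{2k}\Symp_c(M).
$$
Its image consists of formally trivial classes. In particular, the image maps to zero in $\pi_{2k}\Diff_c(M)$.
\end{theorem*}

Formal triviality means that even the derivative of the map gives no obstruction; see Definition~\ref{def:formal}. The generator $\tau_A$ is supported near an isotropic sphere in the class $A$, which is smooth except possibly at one point. Unlike Lagrangian spheres, such spheres exist for homotopical reasons, and $\cA_k$ is often infinite. This leads to the following application (Theorem~\ref{thm:four}, Examples~\ref{ex:toric} and~\ref{ex:spheres}, Theorem~\ref{thm:subcritical}).

\begin{theorem*}
For each of the following manifolds $M$, the group $\pi_0\Symp_c(M)$ is not finitely generated, and it contains a free abelian group of infinite rank consisting of smoothly trivial classes.
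\begin{enumerate}
\item The toric manifold $(\CP^2\#2\overline{\CP}{}^2)\times(S^2)^{n-2}$ for any $n\geq3$, where a line has area $4$, and the two exceptional curves and the sphere factors have area $1$.
\item The product $(S^2)^n$ with areas $1,\dots,1,2$, for any even $n\geq4$.
\item $V\times S^2$, where $S^2$ has area $1$ and $V$ is any closed, simply connected, integral symplectic four-manifold with $b_2\geq3$ that has a homology class of area $0$ and Chern number $1$.
\item Any simply connected subcritical Stein manifold of finite type and real dimension at least $6$ with $b_2\geq2$, $b_4=0$ and primitive first Chern class.
\end{enumerate}
In cases (1), (3) and (4), the group $\pi_{2k}\Symp_c(M)$ has infinite rank for every $k\geq0$.
\end{theorem*}

The simplest instance of (4) is obtained by attaching two Weinstein $2$-handles to a ball. Thus the one-parameter $h$-principle fails for compactly supported symplectomorphisms of subcritical manifolds, and it fails by a group of infinite rank. The closed examples also contrast with the smooth category, where all homotopy groups of the diffeomorphism group of a closed simply connected manifold of even dimension at least $6$ are finitely generated \cite{BKK}.

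The proof has three ingredients. First, holomorphic spheres in $V\times S^2$ in the class $A+[S^2]$ have minimal area, and there are none for a product structure. A family of symplectomorphisms therefore determines a closed moduli space, and we record its homology class $\Phi$ in the space of maps $S^2\to V\times S^2$. Secondly, in a model built from a negative vector bundle over $\CP^1$ the Cauchy--Riemann equation is linear, and a degree argument computes $\Phi$. Thirdly, an $h$-principle transplants the model into $V$. The outcome is the formula
$$
\Phi(\tau_A)=\pm[SO(3)\cdot f]\times[SO(3)]\ \in\ H_6\bigl(\Map(S^2,V)\times\Map(S^2,S^2);\Q\bigr),
$$
where $f$ is a sphere in the class $A$ and $SO(3)$ acts by reparametrization. Only classical transversality is needed.

Several of these ideas have a history. The model is a variant of the families of Kronheimer \cite{Kronheimer}, which were studied further by Abreu and McDuff \cite{AM} and, in products, by Bu\c{s}e \cite{Buse}. Spheres of minimal area in families were used by Seidel \cite{Seidel:CP}. McDuff \cite{McDuff} used the homotopy class of an evaluation map as an invariant, and Smith and Ward \cite{SmithWard} have recently used Gromov--Witten classes in mapping spaces to show that certain diffeomorphisms are not symplectic. The degree argument is modelled on Hersch's centre of mass trick \cite{Hersch}.

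\subsection*{Plan of the paper}
Section~\ref{sec:prelim} collects background and a lemma on mapping spaces. The invariant $\Phi$ is defined in Section~\ref{sec:invariant}. Section~\ref{sec:model} constructs the model twist and computes its invariant. In Section~\ref{sec:twists} we transplant the model and prove the main theorem. Section~\ref{sec:applications} contains the applications.

\section{Preliminaries}
\label{sec:prelim}

We fix integers $n\geq3$ and $k\geq0$. We write $S^2=\C\cup\{\infty\}$, with its usual complex structure $i$, and $D_r=\{|z|\leq r\}$. An area form on $S^2$ is \textbf{standard on $D_r$} if it agrees there with the Euclidean form. The interior of a set $K$ is denoted by $\mathring K$.

\subsection{Convex domains}
Let $I$ be a tame almost complex structure on a symplectic manifold $(U,\omega)$. A compact domain $K\subset U$ is \textbf{$I$-convex} if $\omega=d\lambda$ near $K$, and $\lambda\circ I=d\rho$ near $\partial K$, where $\rho$ is a function that has $\partial K$ as a regular level and increases outwards. A Liouville manifold of finite type is exhausted by $I$-convex domains if $I$ is of contact type on its cylindrical end.

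\subsection{Formally trivial symplectomorphisms}
The group $\Symp_c(M)$ of compactly supported symplectomorphisms of $(M,\Omega)$ carries the direct limit topology. An element of $\pi_{2k}\Symp_c(M)$ is represented by a smooth family $\phi_y$, $y\in[0,1]^{2k}$, with common compact support and with $\phi_y=\id$ on the boundary of the cube. For $k=0$ this is a single map. Put $T=[0,1]^{2k+1}$, and write its points as $t=(y,\theta)$ with $\theta\in[0,1]$.

\begin{definition}
\label{def:formal}
The family $\phi_y$ is \textbf{formally trivial} if there are diffeomorphisms $\phi_t$, $t\in T$, with common compact support, such that
\begin{itemize}
\item $\phi_{y,1}=\phi_y$, and $\phi_t=\id$ on the rest of $\partial T$, and
\item the family $\phi_t^*\Omega$ is homotopic to the constant family, relative to $\partial T$, through non-degenerate $2$-forms that equal $\Omega$ outside a compact set.
\end{itemize}
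\end{definition}

The formally trivial classes form a subgroup of the kernel of $\pi_{2k}\Symp_c(M)\to\pi_{2k}\Diff_c(M)$.

\subsection{Isotropic immersions}
We use the following case of the $h$-principle for isotropic immersions; see \cite[Section~3.4.2]{Gromov}, \cite{Lees} and \cite{EM}.

\begin{theorem}[Gromov, Lees]
\label{thm:hprinciple}
Let $\Delta$ be a closed $2$-disc and $(V,\omega)$ a symplectic manifold of dimension at least $4$. Let $g:\Delta\to V$ be smooth, and let $\Psi:T\Delta\to g^*TV$ be an injective bundle map with isotropic image that equals $dg$ near $\partial\Delta$. If $\int_\Delta g^*\omega=0$, then $(g,\Psi)$ is homotopic through such pairs, relative to a neighborhood of $\partial \Delta$, to $(j,dj)$ for an isotropic immersion $j$.
\end{theorem}

\subsection{Orbits in mapping spaces}
For a map $f:S^2\to Y$, let $[SO(3)\cdot f]\in H_3(\Map(S^2,Y);\Q)$ be the class of the map $SO(3)\to\Map(S^2,Y)$, $\gamma\mapsto f\circ\gamma$. It depends only on the homotopy class of $f$.

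\begin{lemma}
\label{lemma:orbit}
Let $Y$ be a manifold. If some $x\in H^2(Y;\C)$ satisfies $x^2=0$ and $x(f)\neq0$, then $[SO(3)\cdot f]\neq0$.
\end{lemma}

\begin{proof}
Regard $\C$ as a discrete group, and let $Z$ be the homotopy fiber of the cup square $K(\C,2)\to K(\C,4)$. Its only non-zero homotopy groups are $\pi_2(Z)=\pi_3(Z)=\C$. Up to a sign, composition with the Hopf map is $c\mapsto c^2$, and so the Whitehead product is $(c,c')\mapsto 2cc'$. Since $x^2=0$, the class $x$ lifts to a map $Y\to Z$. Hence it suffices to treat a map $f:S^2\to Z$ representing some $c\neq0$.

Let $E_f$ be the component of $f$ in $\Map(S^2,Z)$, and consider the evaluation fibration $E_f\to Z$. The components of its fiber have $\pi_1=\pi_3(Z)$ and no higher homotopy groups. The connecting map $\pi_2(Z)\to\pi_3(Z)$ is, up to sign, the Whitehead product with $f$ \cite{Whitehead}, so it is an isomorphism. Therefore $E_f$ is a $K(\C,3)$, and evaluation is an isomorphism on $\pi_3$.

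The composite $S^3\to SO(3)\to E_f\to Z$ is $f$ composed with the Hopf map, which is $\pm c^2\neq0$. By the Hurewicz theorem, the orbit gives a non-zero element of the torsion-free group $H_3(E_f;\Z)=\C$.
\end{proof}

\section{Holomorphic spheres of minimal area}
\label{sec:invariant}

\subsection{Setup}
Let $(U,\omega)$ be a symplectic manifold of dimension $2n-2$ without boundary, not necessarily compact. Let $\sigma$ be an area form on $S^2$ of total area $a$, and assume that $\omega(\pi_2(U))\subset a\Z$. We give $U\times S^2$ the form $\Omega=\omega+\sigma$. Define
$$
\cX(U)=\{u=(v,g):S^2\to U\times S^2\mid \deg g=1,\ \omega(v)=0,\ c_1(v)=2-n-k\}.
$$
This is a union of components of the space of continuous maps. For $A\in H_2(U;\Z)$, let $\cX_A$ be the part where $v$ represents $A$. If $(f,\id)\in\cX(U)$, we put
$$
\Gamma_f=[SO(3)\cdot f]\times[SO(3)\cdot\id]\in H_6(\cX(U);\Q).
$$

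A holomorphic sphere of area zero is constant, and $2-n-k\neq0$. This gives the following observation, which we use repeatedly.
\begin{equation}
\label{eq:empty}
\text{If $(v,g)\in\cX(U)$, then $v$ is not holomorphic for any tame structure on $U$.}
\end{equation}

Let $K\subset U$ be compact and let $I$ be a tame almost complex structure on $U$. Denote by $\cJ(K,I)$ the contractible space of $\Omega$-tame almost complex structures that equal $I\oplus i$ outside $K\times S^2$.

\begin{definition}
The pair $(K,I)$ is \textbf{confining} if there is a compact set $K'\subset U$ such that, for all $J\in\cJ(K,I)$, every $J$-holomorphic $u\in\cX(U)$ has image in $K'\times S^2$.
\end{definition}

If $U$ is closed, every pair is confining. Here are two further cases. The first is a form of \cite[Lemma~7.2]{AS}.

\begin{lemma}
\label{lemma:confine}
\begin{enumerate}
\item[(a)] If $K$ is $I$-convex, then $(K,I)$ is confining with $K'=K$.
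\item[(b)] Let $K'$ be compact with $K\subset\mathring K'$. There is $\varepsilon>0$, depending only on $\omega$, $I$, $K$ and $K'$, such that $(K,I)$ is confining with this $K'$ whenever $a<\varepsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u=(v,g)$ be $J$-holomorphic. Then $v$ is $I$-holomorphic on $v^{-1}(U\setminus K)$, so it meets $K$ by \eqref{eq:empty}.

(a) Enlarge $K$ slightly to a domain $K^+$ bounded by a level of $\rho$ that is regular for $\rho\circ v$. Put $\Sigma=v^{-1}(K^+)$, and suppose that $\partial\Sigma\neq\emptyset$. If $\nu$ is the outward normal of $\Sigma$, then $\lambda(dv(i\nu))=d\rho(dv(\nu))>0$. By Stokes' theorem, $\int_\Sigma v^*\omega>0$. The integral over the complement of $\Sigma$ is non-negative, which contradicts $\omega(v)=0$. So $\Sigma=S^2$. Now let $K^+$ shrink to $K$.

(b) Suppose that $v$ leaves $K'$. Then it passes through a point of $\partial K'$, and it is non-constant on the corresponding component of $v^{-1}(U\setminus K)$. By the monotonicity lemma \cite[Proposition~4.3.1]{Sikorav}, the $\omega$-area of this component is at least some $\varepsilon>0$ that depends only on the listed data. On this component $u^*\Omega\geq v^*\omega$, and everywhere $u^*\Omega\geq0$. Hence $a=\int u^*\Omega\geq\varepsilon$.
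\end{proof}

\subsection{The invariant}
Let $(K,I)$ be confining. Let $\cG(K)$ be the group of symplectomorphisms with compact support in $\mathring K\times S^2$ that are isotopic to the identity through diffeomorphisms with such support. Its elements preserve $\cX(U)$ and act trivially on the homology of this space.

Let $\phi=(\phi_y)$ represent a class in $\pi_{2k}\cG(K)$. Choose a product structure $J_0=I'\oplus i$ in $\cJ(K,I)$. Choose a family $J_t\in\cJ(K,I)$, $t\in T$, with $J_{y,1}=(\phi_y)_*J_0$ and with $J_t=J_0$ on the rest of $\partial T$. Put
$$
\cM=\{(t,u)\in T\times\cX(U)\mid u\text{ is $J_t$-holomorphic}\}.
$$
By \eqref{eq:empty}, there are no points of $\cM$ over $\partial T$.

Every $u\in\cX(U)$ has area $a$, the smallest positive area of a sphere in $U\times S^2$. So the spheres in $\cM$ are simple and cannot split. They also stay in a compact set. By Gromov compactness, $G=PSL_2(\C)$ acts freely and properly on $\cM$ with compact quotient.

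Each of these spheres meets $\mathring K\times S^2$, again by \eqref{eq:empty}. So by \cite[Sections~3.1 and~3.2]{MS} we can perturb $J_t$ there, for $t$ in the interior of $T$, to make the family regular. Then $\cM$ is a canonically oriented manifold of dimension
$$
2n+2\bigl(2+(2-n-k)\bigr)+(2k+1)=9 .
$$
Thus $\cM\to\cM/G$ is a principal $G$-bundle over a closed oriented $3$-manifold. Since $G/SO(3)$ is contractible, it has a reduction $P\subset\cM$ to $SO(3)$, unique up to isotopy. The manifold $P$ is closed, oriented and $6$-dimensional.

\begin{definition}
$\Phi(\phi)=\Phi^U(\phi)\in H_6(\cX(U);\Q)$ is the image of $[P]$ under $(t,u)\mapsto u$.
\end{definition}

\begin{proposition}
$\Phi$ is a well-defined homomorphism $\pi_{2k}\cG(K)\to H_6(\cX(U);\Q)$.
\end{proposition}

\begin{proof}
Two choices of $\phi_y$, $J_0$ and $J_t$ are joined by a path of such choices, because $\cJ(K,I)$ and the space of product structures in it are contractible. Along this path there are no spheres over $\partial T$. A generic path therefore gives a compact oriented cobordism between the two manifolds $P$, compatible with the maps to $\cX(U)$.

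For $k\geq1$, additivity follows by placing two cubes side by side. For $k=0$, follow a path from $J_0$ to $\phi_*J_0$ by the image under $\phi$ of a path from $J_0$ to $\phi'_*J_0$. This gives
$$
\Phi(\phi\phi')=\Phi(\phi)+\phi_*\Phi(\phi')=\Phi(\phi)+\Phi(\phi').\qedhere
$$
\end{proof}

\subsection{Naturality}

\begin{lemma}
\label{lemma:natural}
Let $(K,I)$ be confining.
\begin{enumerate}
\item[(a)] Let $K_1\subset K$ be compact, and let $I_1$ be a tame structure equal to $I$ outside $K$. Then $(K_1,I_1)$ is confining, and the two pairs give the same invariant for families in $\cG(K_1)$.
\item[(b)] If $U_1\subset U$ is open and contains $K$ and $K'$, then $\Phi^U$ is the image of $\Phi^{U_1}$ under $\cX(U_1)\to\cX(U)$.
\item[(c)] Let $\phi$ be supported in $\mathring K\times\mathring D_r$. Then $\Phi(\phi)$ does not change if $\sigma$ is replaced by a form $\sigma'$ with $\sigma'=\sigma$ on $D_r$, provided that $\sigma'$ satisfies the period condition and $(K,I)$ is confining for $\sigma'$.
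\item[(d)] Let $\Pi:\tilde U\to U$ be a double cover for which the preimage $(\tilde K,\tilde I)$ is confining. If $\phi$ lifts to a family $\tilde\phi$ in $\cG(\tilde K)$, then $\Pi_*\Phi^{\tilde U}(\tilde\phi)=2\Phi^U(\phi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), note that $\cJ(K_1,I_1)\subset\cJ(K,I)$. In (b) the two moduli spaces coincide.

For (c), choose $J_t=J_0$ outside $K\times D_r$. Every sphere in $\cM$ then meets $\mathring K\times\mathring D_r$ by \eqref{eq:empty}, so a perturbation in that set achieves regularity. The resulting family is tame for both forms.

For (d), lift a regular family $J_t$. Every sphere has exactly two lifts, with the same linearized operator. So the new manifold $P$ is an orientation-preserving double cover of the old one.
\end{proof}

\section{The model twist}
\label{sec:model}

\subsection{A sphere of Liouville structures}
Let $E$ be the total space of the bundle
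$$
\cO(-k-3)\oplus\cO(-1)^{\oplus(n-3)}\longrightarrow\CP^1 ,
$$
and let $f_0:S^2\to E$ be the zero section. Then $\dim_\R E=2n-2$ and $c_1(f_0)=2-n-k$. We use an affine coordinate $w$ on $\CP^1$ and the usual fiber coordinates $\zeta_1,\dots,\zeta_{n-2}$. Put $m_1=k+3$ and $m_l=1$ for $l>1$, and define
$$
h_l=(1+|w|^2)^{m_l},\qquad \rho=\sum_l h_l|\zeta_l|^2,\qquad \kappa=\frac{i\,dw\wedge d\bar w}{(1+|w|^2)^2}.
$$
The function $\rho$ and the form $\kappa$ are globally defined, and $\int\kappa=2\pi$.

Let $Q\cong\C^{k+2}$ be the space of polynomials in $w$ of degree at most $k+1$, with the inner product
$$
\langle p,q\rangle=\frac1{2\pi}\int_{\CP^1}\frac{p\,\bar q}{(1+|w|^2)^{k+1}}\,\kappa .
$$
The forms $q\,dw$, $q\in Q$, are the holomorphic $1$-forms with values in $\cO(k+3)$. Their metric duals
$$
\eta_q=\bar q\,h_1^{-1}\,d\bar w
$$
are smooth $(0,1)$-forms with values in $\cO(-k-3)$. The function $\nu_q=|q|^2(1+|w|^2)^{-k-1}$ has mean value $\|q\|^2$. So there is a unique function $\varphi_q$ on $\CP^1$ of mean zero with
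$$
i\partial\bar\partial\varphi_q=(\|q\|^2-\nu_q)\,\kappa .
$$

Choose $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[4,\infty)$. Let $I_q$ be the almost complex structure on $E$ whose $(1,0)$-forms are spanned by
$$
dw,\qquad d\zeta_1+\chi(\rho)\eta_q,\qquad d\zeta_2,\ \dots,\ d\zeta_{n-2}.
$$
This span is invariant under holomorphic changes of trivialization of the line bundles. The structure $I_0$ is the standard one, and the projection $E\to\CP^1$ is $I_q$-holomorphic for every $q$. Finally, put
$$
\rho_q=\rho+\chi(\rho)\varphi_q,\qquad\lambda_q=-d\rho_q\circ I_q .
$$
Neither $I_q$ nor $\lambda_q$ depends on $q$ where $\rho\geq4$.

\begin{lemma}
\label{lemma:tame}
For all sufficiently small $q\neq0$, the form $d\lambda_q$ tames $I_q$.
\end{lemma}

\begin{proof}
First consider the region $\rho\leq1$. Expanding $d\rho$ in the above basis and its conjugate gives
$$
-d\rho\circ I_q=-d\rho\circ I_0+2i(\alpha-\bar\alpha),\qquad \alpha=\zeta_1q\,dw .
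$$
The forms $\xi_1=d\zeta_1+\zeta_1\partial\log h_1+\eta_q$ and $\xi_l=d\zeta_l+\zeta_l\partial\log h_l$ for $l>1$, together with $dw$, are a basis of $(1,0)$-forms for $I_q$. Differentiating and completing the square, we get
$$
d(-d\rho\circ I_q)=2i\sum_l h_l\,\xi_l\wedge\bar\xi_l+2\Bigl(\nu_q+\sum_l m_lh_l|\zeta_l|^2\Bigr)\kappa .
$$
The function $\varphi_q$ contributes $2(\|q\|^2-\nu_q)\kappa$. Hence
\begin{equation}
\label{eq:kahler}
d\lambda_q=2i\sum_l h_l\,\xi_l\wedge\bar\xi_l+2\Bigl(\|q\|^2+\sum_l m_lh_l|\zeta_l|^2\Bigr)\kappa ,
\end{equation}
which is a positive $(1,1)$-form when $q\neq0$.

For $q=0$, formula \eqref{eq:kahler} holds on all of $E$, and the form is positive off the zero section. This covers the region $\rho\geq4$. By continuity it also covers the compact region $1\leq\rho\leq4$ for small $q$.
\end{proof}

The bundle $E$ has no non-zero holomorphic sections. So the elliptic estimate gives a constant $C$ with
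\begin{equation}
\label{eq:elliptic}
\sup|\zeta|\leq C\sup|\bar\partial\zeta|\qquad\text{for all smooth sections $\zeta$ of $E$.}
\end{equation}
Fix $\delta>0$ so small that, for $0<\|q\|\leq2\delta$, Lemma~\ref{lemma:tame} applies, $\rho_q$ has no critical points in $\{\rho\geq1\}$, and $C\sup|\eta_q|<1$. Let $q_*$ be a constant polynomial of norm $\delta$. Write $I_*$, $\lambda_*$, $\rho_*$ for the corresponding objects, and $\omega_*=d\lambda_*$.

The Liouville field of $\lambda_*$ is radial in the fibers where $\rho\geq4$, so it has a complete flow $\psi^s$. The domain $W=\{\rho\leq9\}$ is $I_*$-convex, and its boundary is a Boothby--Wang bundle over the projectivization of $E$. Put
$$
W_s=\psi^{-s}(W),\qquad\Lambda=\bigcap_{s\geq0}W_s .
$$

\begin{lemma}
\label{lemma:skeleton}
The function $\rho_*$ has exactly two critical points, a non-degenerate minimum $o$ and a non-degenerate point of index $2$. The skeleton $\Lambda$ is homeomorphic to $S^2$, and $\Lambda\setminus\{o\}$ is a smooth isotropic open disc.
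\end{lemma}

\begin{proof}
The critical points of $\rho_*$ are those of $\varphi_{q_*}$ on the zero section. The function $\nu_{q_*}$ is a strictly decreasing function of $|w|$. So $\varphi_{q_*}$ is rotationally symmetric, and the integral of $i\partial\bar\partial\varphi_{q_*}$ over each disc $\{|w|\leq r\}$ is negative. Hence $\varphi_{q_*}$ is strictly decreasing in $|w|$, with non-zero derivative. At $w=0$ and $w=\infty$ its Laplacian is non-zero, so these are a non-degenerate maximum and minimum.

Since $d\rho_*=\lambda_*\circ I_*$, the Liouville field is gradient-like for $\rho_*$. Therefore $\Lambda$ consists of $o$ and the stable manifold of the point of index $2$. Such a stable manifold is isotropic \cite[Chapter~11]{CE}.
\end{proof}

\subsection{Construction of the twist}
The sphere $\{\|q\|=\delta\}\subset Q$ and the manifold $S^2\times T$ both have dimension $2k+3$. Choose a smooth map
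$$
q^1:S^2\times T\longrightarrow\{\|q\|=\delta\}
$$
of degree one that equals $q_*$ outside a compact subset of $\mathring D_1\times\mathring T$. For $R>0$ put $q(z,t)=q^1(z/R,t)$. Let $\sigma$ be any area form that is standard on $D_R$. On $E\times S^2$ define
$$
J_t=I_{q(z,t)}\oplus i,\qquad\Omega_t=d\bigl(\lambda_{q(z,t)}\bigr)+\sigma ,
$$
where $\lambda_{q(z,t)}$ is viewed as a $1$-form on $E\times S^2$.

The form $\Omega_t$ is the sum of the fiberwise form $d\lambda_q$, the form $\sigma$, and mixed terms. The mixed terms are supported in $\{\rho\leq4\}\times D_R$ and have size $O(1/R)$. We fix $R$ so large that $\Omega_t$ tames $J_t$ for all $t$.

Put $\Omega=\omega_*+\sigma$. Then $\Omega_t-\Omega$ is the differential of $\lambda_{q(z,t)}-\lambda_*$. This $1$-form has compact support in $\mathring W\times\mathring D_R$ and vanishes for $t\in\partial T$. Moser's argument in the variable $\theta$ gives diffeomorphisms $\phi_t$, supported in $\mathring W\times\mathring D_R$, with
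$$
\phi_t^*\Omega=\Omega_t ,
$$
and with $\phi_t=\id$ whenever $\theta=0$ or $y\in\partial[0,1]^{2k}$. The maps $\phi_y=\phi_{y,1}$ are symplectomorphisms. We call $\phi=(\phi_y)$ the \textbf{model twist}. It does not depend on $\sigma$ outside $D_R$, and we also regard it as a family in $\Symp_c(E\times\C)$.

\begin{lemma}
The model twist is formally trivial in $\mathring W\times\mathring D_R$.
\end{lemma}

\begin{proof}
The almost complex structure $I_q$ is defined for all $q\in Q$. So linear interpolation between $q(z,t)$ and $q_*$ contracts the family $J_t$. The space of pairs consisting of a non-degenerate $2$-form and a structure that it tames projects to both factors with contractible fibers. Hence the family $\Omega_t$ contracts as well, with the same support.
\end{proof}

\subsection{Computing the invariant}

\begin{proposition}
\label{prop:model}
For the pair $(W,I_*)$ and any $\sigma$ that is standard on $D_R$, we have $\Phi^E(\phi)=\pm\Gamma_{f_0}$.
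\end{proposition}

\begin{proof}
The family $(\phi_t)_*J_t$ is tamed by $\Omega$ and has the boundary values required in the definition of $\Phi$. Composition with $\phi_t$ identifies the moduli space of $J_t$ with that of $(\phi_t)_*J_t$. It changes the map to $\cX(E)$ only by a homotopy, since $\phi_{y,\theta}$ can be deformed to $\phi_{y,0}=\id$. So we may compute with $J_t$, or with a small perturbation of it.

\smallskip\noindent\emph{Step 1: reduction to finite dimensions.}
The projection $E\times S^2\to\CP^1\times S^2$ is $J_t$-holomorphic. For a holomorphic $u\in\cX(E)$, both of its components have degree one. So $u$ has a unique reparametrization of the form
$$
w\longmapsto\bigl(\zeta(w),g(w)\bigr),
$$
where $\zeta$ is a section of $E$ and $g\in G$. The Cauchy--Riemann equation becomes
\begin{equation}
\label{eq:CR}
\bar\partial\zeta(w)=-\chi\bigl(|\zeta(w)|^2\bigr)\,\eta_{q(g(w),t)}(w).
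\end{equation}
By \eqref{eq:elliptic} and the choice of $\delta$, every solution has $|\zeta|<1$. The same holds for the equation in which $\chi$ is replaced by $1$. So the two equations have the same solutions, and we may drop $\chi$.

Given $(g,t)$, the equation then has at most one solution. By Serre duality, it has one if and only if the right hand side pairs to zero with all forms $p\,dw$, $p\in Q$. This means that $\Theta(g,t)=0$, where $\Theta:G\times T\to Q$ is defined by
$$
\langle p,\Theta(g,t)\rangle=\frac1{2\pi}\int_{\CP^1}\frac{p(w)\,\overline{q(g(w),t)(w)}}{(1+|w|^2)^{k+1}}\,\kappa\qquad\text{for all }p\in Q .
$$
If $q(\cdot,t)$ is a constant map, then $\Theta(g,t)$ is its value.

\smallskip\noindent\emph{Step 2: regularity.}
Choose a small regular value $c$ of $\Theta$, with $\|c\|<\delta$. Choose $\beta:T\to[0,1]$ that vanishes near $\partial T$ and equals $1$ near all $t$ for which $q(\cdot,t)\not\equiv q_*$. In the definition of $J_t$, replace $q(z,t)$ by $q(z,t)-\beta(t)c$. The new family is still tamed by $\Omega_t$, and Step~1 applies to it with $\Theta-\beta c$ in place of $\Theta$. The zero set of this map is $\cN=\Theta^{-1}(c)$, and it is cut out transversely. Thus $\cM=\cN\times G$.

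At a solution, the linearized Cauchy--Riemann operator preserves the subbundle tangent to the fibers of $E$. On this subbundle it is the Dolbeault operator of $E$, which is injective with cokernel $H^1(E)$. On the quotient it is the Dolbeault operator of $T\CP^1\oplus TS^2$, which is surjective.

The parametrized operator therefore has the same kernel and cokernel as the induced map
$$
T_tT\oplus H^0(T\CP^1\oplus TS^2)\longrightarrow H^1(E).
$$
This map vanishes on infinitesimal reparametrizations. On the complement $T_tT\oplus H^0(TS^2)$ it is $d\Theta$, up to a fixed identification of $H^1(E)$ with $Q$. So the family is regular.

The operator deforms, through triangular operators with the same diagonal, to a complex linear direct sum. Hence the canonical orientation of $\cM$ agrees, up to one global sign, with the orientation of $\Theta^{-1}(c)\times G$.

\smallskip\noindent\emph{Step 3: the degree.}
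View $S^2$ as the boundary of the unit ball $B^3$. Each $g\in G$ is uniquely of the form $g_b\circ\gamma$, where $\gamma\in SO(3)$ and $g_b$ is the hyperbolic translation taking $0$ to $b\in\mathring B^3$. As $b$ tends to $b_0\in S^2$, the map $g_b$ tends to the constant $b_0$, locally uniformly away from $-b_0$. By dominated convergence, $\Theta$ extends continuously to $SO(3)\times B^3\times T$, with
$$
\Theta(\gamma,b,t)=q(b,t)\ \text{ for }b\in S^2,\qquad\Theta(\gamma,b,t)=q_*\ \text{ for }t\in\partial T .
$$
For each $\gamma$, it therefore maps the boundary of the $(2k+4)$-ball $B^3\times T$ to $\{\|q\|=\delta\}$ with degree $\pm1$. It follows that $\cN$ is a closed $3$-manifold, and that the projection $\gamma:\cN\to SO(3)$ has degree $\pm1$.

\smallskip\noindent\emph{Step 4: the homology class.}
We can take $P=\cN\times SO(3)$, where the second factor acts by reparametrization. Shrinking $\zeta$ and $b$ to zero deforms the map $P\to\cX(E)$ into
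$$
(m,\gamma')\longmapsto\bigl(f_0\circ\gamma',\ \gamma(m)\circ\gamma'\bigr).
$$
The map $P\to SO(3)\times SO(3)$, $(m,\gamma')\mapsto(\gamma',\gamma(m)\gamma')$, has degree $\pm1$ by Step~3. Hence $[P]$ maps to $\pm\Gamma_{f_0}$.
\end{proof}

\begin{remark}
\label{rem:shrink}
Conjugate $\phi$ by the product of $\psi^s$ and $z\mapsto e^{s/2}z$. This gives a formally trivial family $\phi^s$ supported in the interior of
$$
C_s=W_s\times D_{R_s},\qquad R_s=e^{-s/2}R .
$$
The sets $C_s$ shrink to $\Lambda\times\{0\}$. The domain $W_s$ is convex for $I_*^s=(\psi^s)^*I_*$. Multiplying the symplectic form by a constant does not affect moduli spaces. So $\Phi^E(\phi^s)=\pm\Gamma_{f_0}$ for the pair $(W_s,I_*^s)$ and any $\sigma$ that is standard on $D_{R_s}$.
\end{remark}

\section{Twists along isotropic spheres}
\label{sec:twists}

Let $V$ be as in (C) or (L). Fix a tame structure $I$ on $V$, of contact type on the end in case (L). Fix $r_0$ with $\pi r_0^2=1/3$. Let $f:S^2\to V$ satisfy $\omega(f)=0$ and $c_1(f)=2-n-k$.

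\subsection{Immersing the model}
Each $W_s$ is homotopy equivalent to $S^2$ by means of $\psi^{-s}\circ f_0$.

\begin{lemma}
\label{lemma:immersion}
For large $s_0$ there is a symplectic immersion $j:(W_{s_0},\omega_*)\to(V,\omega)$ in the homotopy class of $f$, such that $j|_\Lambda$ is injective except for finitely many double points.
\end{lemma}

\begin{proof}
Let $B$ be a small ball around $o$ that is a sublevel set of $\rho_*$. By Lemma~\ref{lemma:skeleton}, $\Delta=\Lambda\setminus\mathring B$ is a closed isotropic disc. By Darboux's theorem there is a smooth map $g:E\to V$ in the class of $f$ that is a symplectic embedding near $B$.

The pair $(E,B)$ is homotopy equivalent to $(S^2,\mathrm{pt})$, and $TE$ and $g^*TV$ have the same first Chern class. So $dg$ extends from a neighborhood of $B$ to a symplectic bundle isomorphism $\Psi:TE\to g^*TV$. The form $g^*\omega-\omega_*$ vanishes near $B$, and it integrates to zero over the generator $[\Delta]$ of $H_2(E,B)$ because $\omega(f)=0$. As $\Delta$ is isotropic, $\int_\Delta g^*\omega=0$.

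Theorem~\ref{thm:hprinciple} now deforms $g|_\Delta$ into an isotropic immersion, relative to a neighborhood of $\partial\Delta$. The symplectic group acts transitively on isotropic frames, so this deformation carries $\Psi|_\Delta$ along to a symplectic bundle isomorphism that extends the differential of the immersion. By the isotropic neighborhood theorem, the immersion and $g|_B$ extend together to a symplectic immersion $j$ of a neighborhood of $B\cup\Delta$. This neighborhood contains $W_{s_0}$ for large $s_0$.

Since $j$ embeds a neighborhood of $B$, every self-intersection of $j|_\Lambda$ involves a point of $\Delta$ outside that neighborhood. Precompose $j$ with a small generic Hamiltonian diffeomorphism supported away from $B$. Then $j(o)$ is not a multiple point, and the self-intersections of $j|_\Lambda$ are transverse double points. There are finitely many if $n=3$, and none if $n\geq4$.
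\end{proof}

\subsection{Separating the sheets}
If $n\geq4$, we can take for our twist the image of $\phi^s$ under $j\times\id$. For $n=3$ we separate the double points in the direction of $\C$, and we use a covering to see that this does not affect the invariant. The proof below covers both cases.

\begin{proposition}
\label{prop:twist}
There is a formally trivial family $\tau_f$ of compactly supported symplectomorphisms of $V\times\mathring D_{r_0}$ with
$$
\Phi^V(\tau_f)=\pm\Gamma_f .
$$
Here $\Phi^V$ is defined by a pair $(K,I)$ and by a form $\sigma$ that is standard on $D_{r_0}$. In case (C) we take $K=V$ and $\sigma$ of area $1$. In case (L), $K$ is any sufficiently large $I$-convex domain and $\sigma$ has any area.
\end{proposition}

\begin{proof}
\emph{Step 1: a double cover.}
Let $\{e_l,e_l'\}\subset\Lambda$ be the pairs of points identified by $j$. The quotient of $\Lambda\times\{\pm\}$ by the relations $(e_l,\pm)\sim(e_l',\mp)$ is a double cover of $j(\Lambda)$, to which $j|_\Lambda$ lifts injectively. The set $j(\Lambda)$ is homeomorphic to a finite complex, so it is a retract of an open neighborhood $U\subset V$. Hence the cover extends to a double cover $\Pi:\tilde U\to U$.

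Choose a compact neighborhood $K_1\subset U$ of $j(\Lambda)$, and let $\tilde K_1=\Pi^{-1}(K_1)$ and $\tilde I=\Pi^*I$. After increasing $s_0$, we have $j(W_{s_0})\subset\mathring K_1$, and the two lifts $j_\pm:W_{s_0}\to\tilde U$ are embeddings.

By Lemma~\ref{lemma:confine}(b), there is a positive integer $m$ such that the following holds for area forms of total area $1/m$. The pair $(K_1,I)$ is confining in $V$ with $K'\subset U$, and the pair $(\tilde K_1,\tilde I)$ is confining in $\tilde U$. Choose $r<r_0$ with $\pi r^2<1/m$, and an area form $\sigma'$ of total area $1/m$ that is standard on $D_r$.

\smallskip\noindent\emph{Step 2: definition of $\tau_f$.}
Choose a compactly supported function $H$ on $E$ with $|H|<r$ and $H(e_l)\neq H(e_l')$ for all $l$. For the appropriate sign, the Hamiltonian flow $h^\mu$ of $\pm H\cdot\operatorname{Im}z$ on $E\times\C$ satisfies
$$
h^\mu(e,0)=(e,\mu H(e)).
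$$
So the symplectic immersion $\iota=(j\times\id)\circ h^1$ is injective on $\Lambda\times\{0\}$, and hence on a neighborhood of this set. Choose $s>s_0$ so large that $\iota$ embeds $C_s$, and that
$$
h^\mu(C_s)\subset\mathring W_{s_0}\times\mathring D_r\qquad\text{for }0\leq\mu\leq1 .
$$
Define $\tau_f=\iota\circ\phi^s\circ\iota^{-1}$, extended by the identity. This family is supported in $\mathring K_1\times\mathring D_r$, and it is formally trivial there by Remark~\ref{rem:shrink}.

\smallskip\noindent\emph{Step 3: the invariant.}
By parts (a), (c) and (b) of Lemma~\ref{lemma:natural}, applied in this order, $\Phi^V(\tau_f)$ is the image of the class $\Phi^U(\tau_f)$ defined by $(K_1,I)$ and $\sigma'$. We use $\sigma'$ from now on.

The two lifts $(j_\pm\times\id)\circ h^1$ of $\iota$ embed $C_s$ with disjoint images. Let $\tau_\pm$ be the images of $\phi^s$ under these lifts. The pointwise product $\tau_+\tau_-$ lifts $\tau_f$, so Lemma~\ref{lemma:natural}(d) gives
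\begin{equation}
\label{eq:transfer}
2\Phi^U(\tau_f)=\Pi_*\Phi^{\tilde U}(\tau_+)+\Pi_*\Phi^{\tilde U}(\tau_-).
\end{equation}

The maps $(j_\pm\times\id)\circ h^\mu$ embed $C_s$ for every $\mu\in[0,1]$. Thus $\tau_\pm$ is homotopic in $\cG(\tilde K_1)$ to the image of $\phi^s$ under $j_\pm\times\id$. Choose a tame structure $I_\pm$ on $\tilde U$ that equals $(j_\pm)_*I_*^s$ near $j_\pm(W_s)$ and equals $\tilde I$ outside $\tilde K_1$. By Lemma~\ref{lemma:natural}(a), we may compute with the pair $(j_\pm(W_s),I_\pm)$.

This domain is convex, so by Lemma~\ref{lemma:confine}(a) all the spheres lie in $j_\pm(W_s)\times S^2$. The moduli space is therefore that of the model. By Lemma~\ref{lemma:natural}(b) and Remark~\ref{rem:shrink}, each term on the right of \eqref{eq:transfer} maps to $\pm\Gamma_f$ in $H_6(\cX(V);\Q)$. The two signs agree, since both are the sign of the same model. Dividing by $2$ finishes the proof.
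\end{proof}

\subsection{Summary}
For each $A\in\cA_k$, choose a sphere $f$ in the class $A$. Write $\tau_A=\tau_f$ and $\Gamma_A=\Gamma_f$. We do not need to know whether $\tau_A$ depends on the choices made.

\begin{theorem}
\label{thm:main}
Let $M$ be as in (C) or (L), and let $k\geq0$. The classes $\tau_A\in\pi_{2k}\Symp_c(M)$, $A\in\cA_k$, are formally trivial and form a basis of a free abelian subgroup.
\end{theorem}

\begin{proof}
Formal triviality is part of Proposition~\ref{prop:twist}.

Commutativity is an issue only for $k=0$. The disc $D_{r_0}$ has area $1/3$, so a Hamiltonian isotopy of $S^2$, or of $\C$, displaces it. Conjugating $\tau_A$ by this isotopy moves its support off that of $\tau_{A'}$. So the two classes commute.

Suppose that a finite product $\prod\tau_A^{m_A}$ is null-homotopic in $\Symp_c(M)$. In case (C), the null-homotopy lies in $\cG(V)$. In case (L), it is supported in $\mathring K\times\mathring D_r$ for a large $I$-convex domain $K$ and some $r\geq r_0$. We then choose $\sigma$ to be standard on $D_r$, and the null-homotopy lies in $\cG(K)$. In both cases Proposition~\ref{prop:twist} gives
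$$
\sum_A\pm m_A\Gamma_A=0 .
$$
Each $\Gamma_A$ is non-zero, by Lemma~\ref{lemma:orbit} for $Y=V$ and $Y=S^2$ and by the K\"unneth theorem. These classes lie in different summands $H_6(\cX_A;\Q)$ of $H_6(\cX(V);\Q)$. Hence all $m_A$ vanish.
\end{proof}

\begin{remark}
\label{rem:squarezero}
A class $A$ with $c_1(A)\neq0$ is not torsion. So the condition on $x$ in the definition of $\cA_k$ is automatic if $H^4(V;\Q)=0$, which includes case (L) for $n=3$.

It is also automatic if $V$ is a closed four-manifold. There $\omega(A)=0$ forces $b_2\geq2$, and then the null vectors of the intersection form span $H^2(V;\C)$.
\end{remark}

\section{Applications}
\label{sec:applications}

\subsection{Closed manifolds}
A finitely generated group can contain a free abelian group of infinite rank, so infinite generation of $\pi_0\Symp(M)$ needs one more argument. In case (C), let $F\in H_2(M;\Z)$ be the class of the sphere factor.

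\begin{proposition}
\label{prop:notfg}
In case (C), suppose that the classes $A+F$, $A\in\cA_0$, lie in infinitely many orbits of $\Symp(M)$. Then $\pi_0\Symp(M)$ is not finitely generated.
\end{proposition}

\begin{proof}
Suppose that $\phi_1,\dots,\phi_m$ generate the group, and that this list is closed under inverses. Let $J_0=I\oplus i$, and choose paths of tame structures from $J_0$ to each $(\phi_l)_*J_0$. By Gromov compactness, the spheres of area $1$ that are holomorphic for some structure on these paths represent a finite set $\mathcal S$ of homology classes. Choose $A\in\cA_0$ such that $A+F$ is not in $\Symp(M)\cdot\mathcal S$.

The twist $\tau_A$ is symplectically isotopic to a word $\phi$ in the $\phi_l$. Concatenating translates of the chosen paths gives a path from $J_0$ to $\phi_*J_0$. All holomorphic spheres of area $1$ along this path have classes in $\Symp(M)\cdot\mathcal S$. So the path has no spheres in $\cX_A$, and by compactness neither has a small regular perturbation of it.

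Hence the $\cX_A$-component of $\Phi(\phi)$ vanishes. But $\Phi(\phi)=\Phi(\tau_A)=\pm\Gamma_A$ is a non-zero class in $H_6(\cX_A;\Q)$.
\end{proof}

\begin{theorem}
\label{thm:four}
Let $(V,\omega)$ be a closed, simply connected symplectic four-manifold with $[\omega]$ integral and $b_2(V)\geq3$. Suppose that some $A_1\in H_2(V;\Z)$ has $\omega(A_1)=0$ and $c_1(A_1)=1$. Let $M=V\times S^2$, where $S^2$ has area $1$. Then $\pi_0\Symp(M)$ is not finitely generated, and for every $k\geq0$ the kernel of $\pi_{2k}\Symp(M)\to\pi_{2k}\Diff(M)$ contains a free abelian group of infinite rank.
\end{theorem}

\begin{proof}
Let $L=\ker\omega\cap\ker c_1\subset H_2(V;\Z)$, a lattice of rank $b_2-2\geq1$. By Remark~\ref{rem:squarezero},
$$
\cA_k=-(k+1)A_1+L .
$$
This set is infinite, so the second claim follows from Theorem~\ref{thm:main}.

The intersection form is non-degenerate on $\ker\omega\subset H_2(V;\R)$, and $L$ spans a hyperplane in this space. Such a hyperplane can be totally isotropic only if $b_2=3$. In that case $\ker\omega$ is definite, because $b^+$ is odd. So $L$ always contains a class of non-zero square, and $A\cdot A$ takes infinitely many values on $\cA_0$.

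Symplectomorphisms of $M$ preserve the form $(x,x')\mapsto\int_Mx\,x'\,[\Omega]$ on $H^2(M;\R)$. This form is the orthogonal sum of the intersection form on $[\omega]^\perp\subset H^2(V;\R)$ and a non-degenerate form on the span of $[\omega]$ and $[\sigma]$. A class $A\in\cA_0$ vanishes on the second summand, and $F$ vanishes on the first. So the dual form takes the value $A\cdot A+\mathrm{const}$ on $A+F$. These classes therefore lie in infinitely many orbits, and Proposition~\ref{prop:notfg} applies.
\end{proof}

\begin{remark}
Let $V$ be simply connected with $b_2\geq3$ and $c_1$ primitive; the latter holds for every blow-up. Every open cone in $H^2(V;\R)$ contains an integral class that, together with $c_1$, is part of a basis of $H^2(V;\Z)$. So any symplectic form on $V$ can be slightly perturbed and then rescaled to satisfy the hypotheses of Theorem~\ref{thm:four}.
\end{remark}

For a toric manifold $M$ the orbit condition is easy to check. All of $H^2(M;\R)$ is of type $(1,1)$, so by the Hodge--Riemann relations the form $\int x\,x'\,[\Omega]^{n-2}$ is definite on the orthogonal complement of $[\Omega]$. Hence $\Symp(M)$ acts on $H_2(M;\Z)$ through a finite group, and Proposition~\ref{prop:notfg} applies as soon as $\cA_0$ is infinite.

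\begin{example}
\label{ex:toric}
Let $Y$ be the toric blow-up of $\CP^2$ at two points, where the line $\ell$ has area $4$ and the exceptional curves $E_1,E_2$ have area $1$. For $n\geq3$ put $V=Y\times(S^2)^{n-3}$, with spheres of area $1$. Let $d=n+k-2$ and
$$
A=d\,\ell-m_1E_1-m_2E_2,\qquad m_1+m_2=4d .
$$
Then $\omega(A)=0$ and $c_1(A)=-d$. The classes Poincar\'e dual to $\ell-E_1$ and $\ell-E_2$ have square zero, and their values $d-m_1$ and $d-m_2$ on $A$ do not both vanish. So $\cA_k$ is infinite for every $k$.

Thus the toric manifold $M=Y\times(S^2)^{n-2}$ has an infinitely generated symplectic mapping class group, and $\pi_{2k}\Symp(M)$ has infinite rank for all $k\geq0$.
\end{example}

\begin{example}
\label{ex:spheres}
Let $n\geq4$, and let $V=(S^2)^{n-1}$ with areas $1,\dots,1,2$. Suppose that $n+k$ is even, and put $d=(n+k-2)/2$. Consider the classes
$$
A=(m_1,\dots,m_{n-2},d),\qquad m_1+\dots+m_{n-2}=-2d .
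$$
They have $\omega(A)=0$ and $c_1(A)=-2d=2-n-k$. The area class of the last factor has square zero and is non-zero on $A$. So $\cA_k$ is infinite.

Thus for $M=(S^2)^n$ with areas $1,\dots,1,2$, the group $\pi_{2k}\Symp(M)$ has infinite rank whenever $n+k$ is even. If $n$ is even, then $\pi_0\Symp(M)$ is not finitely generated.
\end{example}

\subsection{Subcritical Stein manifolds}
By a theorem of Cieliebak \cite{Cieliebak}, see also \cite[Chapter~14]{CE}, a subcritical Stein manifold of finite type, with its complete symplectic structure, is symplectomorphic to $V\times\C$ for a Weinstein manifold $V$ of finite type.

\begin{theorem}
\label{thm:subcritical}
Let $M$ be a simply connected subcritical Stein manifold of finite type and real dimension $2n\geq6$. Suppose that $b_2(M)\geq2$, that $b_4(M)=0$, and that $c_1(M)$ is primitive. Then for every $k\geq0$ the formally trivial classes in $\pi_{2k}\Symp_c(M)$ form an abelian group of infinite rank. The group $\pi_0\Symp_c(M)$ is not finitely generated.
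\end{theorem}

\begin{proof}
Write $M=V\times\C$. Every class in $H_2(V;\Z)$ is spherical and has area zero. The homomorphism $c_1:H_2(V;\Z)\to\Z$ is onto and has infinite kernel. By Remark~\ref{rem:squarezero}, every $\cA_k$ is infinite, and Theorem~\ref{thm:main} applies.

A translation of $\C$ displaces any compact subset of $M$, so $\pi_0\Symp_c(M)$ is abelian. Since it has infinite rank, it is not finitely generated.
\end{proof}

The condition $b_4=0$ is automatic in real dimensions $6$ and $8$, where all handles have index at most $3$. In every dimension $2n\geq6$, examples are obtained by attaching two or more $2$-handles to the ball, with framings chosen so that $c_1$ is primitive.

\begin{remark}
Our construction needs a spherical class with zero area and non-zero Chern number. It therefore says nothing about monotone manifolds, or about manifolds with $c_1=0$ such as $\C^n$. We also leave open whether the twists stay non-trivial when the model is embedded in a Liouville manifold that does not split off a factor $\C$.
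\end{remark}

\end{document}
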